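\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dv}{div}

\title[Volumes and growth of periodic orbits]{A Brauer--Siegel theorem for reductive groups and the growth of periodic orbits}
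\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{tocdepth}{1}

\begin{abstract}
We prove that the volume of a periodic adelic orbit of a reductive group is the square root of its discriminant, up to a subpolynomial factor. We deduce the exact growth exponent of the number of such orbits of bounded volume, for semisimple subgroups whose normaliser is an extension of a finite commutative group by the subgroup.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For number fields of bounded degree, the Brauer--Siegel theorem~\cite{Bra} says that the class number times the regulator is~$|\mathrm{disc}|^{1/2+o(1)}$. It was extended to algebraic tori, at maximal level, in~\cite{Tsi} and~\cite{UY2}. For maximal tori of~$PGL(n)$ it was extended to arbitrary level in~\cite{ELMV2}: a packet of periodic torus orbits has volume~$\Delta^{1/2+o(1)}$, where~$\Delta$ is the discriminant of a lattice in the Lie algebra. For arbitrary subtori of~$GL(n)$, a discriminant of this kind is compared with the level and the splitting field in~\cite[Th.~5.1]{RY}, up to polynomial equivalence.

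For semisimple groups, volumes are known exactly at parahoric level~\cite{Pra}. They are also known for the stabiliser of a lattice in the standard representation of a classical group (see~\cite{GY},~\cite{Cho}). The periodic orbits of homogeneous dynamics and the special subvarieties of Shimura varieties are in general of neither kind, because their level is cut out by an ambient group. Their volume is known to lie between two unspecified powers of the discriminant: see~\cite[\S17]{EMV}, \cite[App.~B]{EMMV} and~\cite[App.~A]{ELMW}. Likewise, for a semisimple subgroup with finite centraliser, the number of closed orbits of volume at most~$V$ is bounded by an unspecified power of~$V$ (\cite[\S10]{EMV}). The true growth has been found in particular cases, such as totally geodesic surfaces in some Bianchi manifolds~\cite{Jun}.

These works leave two exponents undetermined. In this article we compute the first one for all reductive groups, and the second one for a class of subgroups which contains all semisimple symmetric subgroups.

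The following example shows what to expect. Let~$H$ be the special orthogonal group of~$x^2+y^2+Nz^2$, with~$N$ squarefree. By Siegel's formula the mass of the genus is~$N^{1+o(1)}$. The integral matrices in the Lie algebra form a lattice on which the trace form is~$\mathrm{diag}(-2,-2N,-2N)$, of discriminant~$8N^2$.

\begin{definition}\label{def:mass}
Let~$H\leq GL(n)$ be a connected reductive~$\Q$-subgroup with no non-trivial character over~$\Q$, and let~$e_1,\ldots,e_d$ be a basis of~$\h\cap M_n(\Z)$. The \emph{discriminant} of~$H$ is the positive integer
\[
\Delta(H):=\left|\det\bigl(\tr(e_ie_j)\bigr)\right|.
\]
With~$H(\wh{\Z}):=H(\A_f)\cap GL(n,\wh{\Z})$, the \emph{mass} of~$H$ is
\[
\mass(H):=\vol\bigl(H(\Q)\backslash H(\A)/H(\wh{\Z})\bigr),
\]
computed with the Haar measure on~$H(\R)$ defined by the trace form.
\end{definition}

If~$H$ is semisimple and simply connected and~$H(\R)$ has no compact factor, the mass is the covolume of~$H(\Z)$. The \emph{degree} of~$H$ is the degree of its closure in~$\PP^{n^2}\supseteq M_n$. We write~$\nu(\Delta)$ for the number of primes dividing~$\Delta$.

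\begin{theorem}\label{thm:BS}
Let~$H$ be as in Definition~\ref{def:mass}, of degree at most~$D$. Let~$\Delta=\Delta(H)$ and let~$R$ be the product of the primes dividing~$\Delta$. For every~$\varepsilon>0$ there is~$c=c(n,D,\varepsilon)$ such that
\begin{equation}\label{eq:BS}
c^{-1}R^{-\varepsilon}\leq \mass(H)/\Delta^{1/2}\leq c\,R^{\varepsilon}.
\end{equation}
If~$H$ is semisimple then, for some~$c$ depending only on~$n$,
\begin{equation}\label{eq:BSss}
c^{-1-\nu(\Delta)}\leq \mass(H)/\Delta^{1/2}\leq c^{1+\nu(\Delta)}.
\end{equation}
\end{theorem}

Both the~$\Q$-form of~$H$ and its position in~$GL(n)$ may vary freely. By restriction of scalars, the theorem applies uniformly to groups over number fields of bounded degree. The constant in~\eqref{eq:BS} is ineffective, as in the classical theorem.

Let~$(G,X)$ be a Shimura datum with~$G$ adjoint and let~$K\leq G(\A_f)$ be a neat compact open subgroup. We embed~$G$ in~$GL(n)$ by the adjoint action on a~$K$-stable lattice of~$\g$, and give~$X$ the metric defined by the Killing form.

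\begin{corollary}\label{cor:special}
Let~$(H,X_H)$ range over the Shimura subdata of~$(G,X)$ for which~$H$ is the generic Mumford--Tate group on~$X_H$. Then the image of~$Sh_{K\cap H(\A_f)}(H,X_H)$ in~$Sh_K(G,X)$ has volume~$\Delta(H)^{1/2+o(1)}$.
\end{corollary}

In dimension zero the volume is the number of points. In general it is, up to a constant depending on the dimension, the degree in the Baily--Borel compactification (\cite{Mum}).

We turn to the second exponent. Let now~$G$ be a simply connected semisimple~$\Q$-group and~$K\leq G(\A_f)$ a compact open subgroup. Let~$H_0\subsetneq G$ be a connected semisimple~$\Q$-subgroup with finite centraliser, and let~$N$ be its normaliser. The group~$A:=N/H_0$ is finite. We fix a Haar measure on~$H_0(\R)$.

\begin{definition}
A \emph{packet} is the image~$Y(H,g)$ of a set~$H(\A)g$ in~$G(\Q)\backslash G(\A)/K$, where~$H\leq G$ is a~$\Q$-subgroup and~$g\in G(\A)$ satisfies~$g_\infty^{-1}H_\R\, g_\infty=H_{0,\R}$.
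\end{definition}

A packet is a finite union of closed~$H_0(\R)$-orbits of finite volume.

\begin{theorem}\label{thm:count}
Assume that~$A$ is commutative. Let~$\delta$ be the rational number attached to~$(G_\C,H_{0,\C})$ in Definition~\ref{def:delta}. Then~$\delta>0$, and there is~$c$ such that the number~$\mathcal N(V)$ of packets of volume at most~$V$ satisfies, for large~$V$,
\begin{equation}\label{eq:count}
V^{\delta}(\log V)^{-1}\ll \mathcal N(V)\ll V^{\delta}(\log V)^{c}.
\end{equation}

Assume moreover that~$H_0(\R)$ has no compact factor, and that~$N$ acts trivially on the kernel~$\Phi$ of the simply connected cover of~$H_0$ (this is automatic if~$\Phi$ has order at most two). Then~\eqref{eq:count} also holds for the number of closed~$H_0(\R)$-orbits of volume at most~$V$.
\end{theorem}

\begin{corollary}\label{cor:sym}
Assume that~$H_0$ is the fixed group of an involution of~$G$. Let~$\alpha_i$ be the simple restricted roots of~$G_\C/H_{0,\C}$, and let~$2\rho=\sum n_i\alpha_i$ be the sum of the positive restricted roots, counted with multiplicity. Then~\eqref{eq:count} holds with~$\delta=2/\min_i n_i$.
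\end{corollary}

For instance,~$\delta=2/(m-1)$ for~$SO(m)\leq SL(m)$ with~$m\geq3$, and~$\delta=1/8$ for~$F_4\leq E_6$, whatever the~$\Q$-forms.

Theorem~\ref{thm:count} is related to the counting of rational points on homogeneous varieties. Asymptotics for~$G/H_0$ are proved in~\cite{GO} when~$H_0$ is maximal and there are finitely many adelic orbits. See~\cite{Man} for recent results, which include upper bounds on spherical varieties with disconnected stabiliser. Rational points of~$G/H_0$ are used in~\cite{Urb} to bound degrees of Hodge loci. Our packets are ordered by volume, and they are parametrised by~$G/N$, whose rational points come from infinitely many twists of~$G/H_0$ when~$A\neq1$.

We do not determine the power of~$\log V$, and we do not treat non-commutative~$A$. For~$SL(2)^g\leq Sp(2g)$, where~$A=\mathfrak S_g$, the question involves counting number fields of degree~$g$.

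\subsection*{Summary of the article}
In~\S\ref{sec:smooth} we show that the closure of~$H$ in~$GL(n)_{\Z_p}$ is smooth as soon as~$p>\deg H$, however deep the level. In~\S\ref{sec:local} we deduce that local volumes are governed by the local discriminant, uniformly in~$p$. Theorem~\ref{thm:BS} is proved in~\S\ref{sec:global} and Corollary~\ref{cor:special} in~\S\ref{sec:special}. In~\S\ref{sec:param} we parametrise packets by~$W=G/N$, express the discriminant as a height on~$W$ and define~$\delta$. In~\S\ref{sec:orbits} we count~$p$-adic orbits on~$W$. We pass from local orbits to packets in~\S\ref{sec:upper} and~\S\ref{sec:lower}, and we prove Theorem~\ref{thm:count} in~\S\ref{sec:proof}.

We refer to~\cite{PR} for Lang's theorem, strong approximation and the finiteness of class numbers. We also use that for a simply connected semisimple~$\Q$-group~$L$ the sets~$H^1(\Q_p,L)$ are trivial and~$H^1(\Q,L)\to H^1(\R,L)$ is bijective (\cite[Ch.~6]{PR}). We call this last fact the Hasse principle.

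\section{Smoothness of integral models}\label{sec:smooth}
\emph{A non-reduced group scheme in characteristic~$p$ has multiplicity at least~$p$. Since degrees are constant in flat families, it cannot be the reduction of a group of degree less than~$p$.}

\begin{theorem}\label{thm:smooth}
Let~$H\leq GL(n)_{\Q_p}$ be an algebraic subgroup of degree at most~$D$, and let~$\cH$ be its schematic closure in~$GL(n)_{\Z_p}$. Then~$\cH_{\ol{\F}_p}$ has at most~$D$ connected components. If~$p>D$, then~$\cH$ is smooth over~$\Z_p$ and~$\Lie\cH=\h\cap M_n(\Z_p)$.
\end{theorem}

\begin{proof}
Let~$k=\ol{\F}_p$ and~$d=\dim H$. The closure~$\ol{\cH}$ of~$H$ in~$\PP^{n^2}_{\Z_p}$ is flat, so its two fibres have the same Hilbert polynomial. Hence
\begin{equation}\label{eq:deg}
\sum_Z \ell_Z\cdot\deg Z\leq D,
\end{equation}
where~$Z$ ranges over the~$d$-dimensional components of~$\ol{\cH}_k$ and~$\ell_Z$ is the length of the local ring at the generic point of~$Z$.

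The scheme~$\cH=\ol{\cH}\cap GL(n)_{\Z_p}$ is a flat group scheme. Thus~$L:=\cH_k$ is a group scheme of dimension~$d$ which is open in~$\ol{\cH}_k$. Its connected components are irreducible and are translates of each other, so they have a common multiplicity~$\ell$. From~\eqref{eq:deg} we get
\[
\ell\cdot\#\pi_0(L)\leq D.
\]

By the structure theorem for algebraic groups over a perfect field (\cite[III, \S3, no.~6]{DG}), there are~$r\geq0$ and~$s_1,\ldots,s_r\geq1$ such that
\[
\wh{\mathcal O}_{L,1}\simeq k[[x_1,\ldots,x_d,y_1,\ldots,y_r]]/(y_1^{p^{s_1}},\ldots,y_r^{p^{s_r}}).
\]
As~$L_{red}$ is smooth,~$\ell$ is the Hilbert--Samuel multiplicity of this ring, namely~$p^{s_1+\cdots+s_r}$. If~$p>D$ this forces~$r=0$. Then~$L$ is smooth, and so is~$\cH$. Finally,~$\Lie\cH$ is a direct summand of~$M_n(\Z_p)$ which spans~$\h$, so it equals~$\h\cap M_n(\Z_p)$.
\end{proof}

\subsubsection*{Remarks}
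The bound is sharp for every~$p$. The norm one torus of~$\Q_p(p^{1/p})$, acting on the ring of integers, has degree~$p$, and its special fibre has equation~$x_0^p=1$. For group schemes of bounded complexity over a field, smoothness in sufficiently large characteristic is proved in~\cite{MST}.

\medskip
The degree is bounded for all the groups we shall need.

\begin{lemma}\label{lem:degree}
Let~$H\leq GL(n)_\C$ be generated by unipotent one-parameter subgroups and by cocharacters with weights in~$[-w,w]$. Then~$\deg H$ is bounded in terms of~$n$ and~$w$. In particular, the degree of a connected semisimple subgroup is bounded in terms of~$n$.
\end{lemma}

\begin{proof}
Let~$Z\subsetneq H$ be closed and irreducible with~$1\in Z$. Then~$\ol{ZU}$ is strictly larger than~$Z$ for one of the generating subgroups~$U$. Hence a product~$U_1\cdots U_d$ is dense in~$H$, where~$d=\dim H$. The product map is a dominant rational map~$\PP^d\dashrightarrow\ol H$ given by forms of degree at most~$e=d(n+2w)$. B\'ezout's theorem gives~$\deg H\leq e^d$.
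\end{proof}

\section{Local volumes}\label{sec:local}

Let~$H\leq GL(n)_{\Q_p}$ be connected and reductive, of dimension~$d$ and degree at most~$D$. Let~$e_1,\ldots,e_d$ be a basis of~$\h_{\Z_p}:=\h\cap M_n(\Z_p)$, and let~$\omega$ be the invariant~$d$-form with~$\omega(e_1\wedge\cdots\wedge e_d)=1$. We set~$H(\Z_p):=H(\Q_p)\cap GL(n,\Z_p)$ and
\[
\Delta_p(H):=\left|\det\bigl(\tr(e_ie_j)\bigr)\right|_p^{-1},\qquad v_p(H):=\int_{H(\Z_p)}|\omega|_p.
\]
Let~$L_p(H)$ be the value at~$1$ of the local Artin factor of the character group of~$H_{\ol{\Q}_p}$. It lies between~$2^{-n}$ and~$2^n$.

\begin{proposition}\label{prop:local}
\leavevmode
\begin{enumerate}
\item For every~$p$ we have~$p^{-2d}\leq v_p(H)\leq p^{2n^2}$.
\item If~$p>D$, then~$v_p(H)=p^{-d}\,\#\cH(\F_p)$ and~$2^{-d}\leq v_p(H)\leq 2^dD$.
\item If~$p>D$ and~$\Delta_p(H)=1$, then~$\cH$ is reductive with connected fibres, and~$|\log(L_p(H)v_p(H))|\leq 2n/p^2$.
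\end{enumerate}
\end{proposition}

\begin{proof}[Proof of (1)]
The exponential is a bijection from~$p^2M_n(\Z_p)$ onto the group~$1+p^2M_n(\Z_p)$. Let~$u\in p^2M_n(\Z_p)$ and let~$f$ be a polynomial vanishing on~$H$. Then~$f(\exp tu)$ is a power series in~$t$ which converges on~$\Z_p$. It is zero if~$u\in\h$. It is also zero if~$\exp u\in H$, because it then vanishes on~$\Z$. Thus~$\exp u\in H$ if and only if~$u\in\h$.

The congruence subgroup of level~$p^2$ in~$H(\Z_p)$ is therefore~$\exp(p^2\h_{\Z_p})$. Its volume is~$p^{-2d}$, since the Jacobian~$\det((1-e^{-\ad u})/\ad u)$ is a unit. Its index is at most~$p^{2n^2}$.
\end{proof}

\begin{proof}[Proof of (2)]
By Theorem~\ref{thm:smooth}, the scheme~$\cH$ is smooth and~$\omega$ generates its module of invariant~$d$-forms. The equality is then Weil's formula~\cite[Th.~2.2.5]{Wei}. A connected linear algebraic group of dimension~$d$ over~$\F_p$ has between~$(p-1)^d$ and~$(p+1)^d$ points (\cite[Lem.~3.5]{Nor}), and there are at most~$D$ components.
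\end{proof}

\begin{proof}[Proof of (3)]
Let~$L$ be the neutral component of~$\cH_{\ol{\F}_p}$ and let~$U$ be its unipotent radical. Since~$\Lie L=\h_{\Z_p}\otimes\ol{\F}_p$ and~$\Delta_p(H)=1$, the trace form is non-degenerate on~$\Lie L$. The group~$U$ acts trivially on the composition factors of the~$L$-module~$\ol{\F}_p^{\,n}$, so~$\Lie U$ is in the kernel of this form. Hence~$U=1$.

By~\cite[Prop.~3.1.3]{Con}, if the fibres of a smooth separated group scheme of finite presentation have reductive neutral components, these form a reductive subgroup scheme which is open and closed. Here this subscheme contains the dense subscheme~$H$, so it is~$\cH$.

By Lang's theorem,~$\#\cH(\F_p)$ is the product of the orders of~$\cH^{der}(\F_p)$ and of~$(\cH/\cH^{der})(\F_p)$. The order formulas for tori and for semisimple groups (\cite[\S11]{Ste}) give
\[
L_p(H)\,v_p(H)=\prod_i(1-\zeta_ip^{-d_i}).
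\]
There are at most~$n$ factors, the~$\zeta_i$ are roots of unity, and~$d_i\geq2$.
\end{proof}

The Haar measure on~$H(\Q_p)$ defined by the trace form is~$\mu_H:=\Delta_p(H)^{-1/2}|\omega|_p$. Using~(1) for~$p\leq D$ and~(2) for~$p>D$, we get
\begin{equation}\label{eq:localvol}
v_p(H)\asymp1\qquad\text{and}\qquad\mu_H(H(\Z_p))\asymp\Delta_p(H)^{-1/2},
\end{equation}
with constants which depend only on~$n$ and~$D$.

\section{Proof of Theorem~\ref{thm:BS}}\label{sec:global}

\subsection{Tamagawa numbers}
Let~$\tau(H)$ be the Tamagawa number of~$H$, and let~$\ker^1(\Q,H)\subseteq H^1(\Q,H)$ be the set of everywhere locally trivial classes. The Galois group of~$\Q$ acts on the based root datum of~$H$ through a finite group~$\Gamma=Gal(F/\Q)$. As~$\Gamma$ embeds in~$GL(n,\Z)$, its order~$e$ is bounded in terms of~$n$.

\begin{lemma}\label{lem:tam}
The numbers~$\tau(H)$,~$\tau(H)^{-1}$ and~$\#\ker^1(\Q,H)$ are bounded in terms of~$n$.
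\end{lemma}

\begin{proof}
Let~$Z$ be the centre of the dual group of~$H$. By~\cite[\S\S4--5]{Ko1}, \cite{Ko3} and the Hasse principle,
\[
\#\ker^1(\Q,H)=\#\ker^1(\Q,Z),\qquad \tau(H)=\#\pi_0(Z^\Gamma)/\#\ker^1(\Q,Z).
\]
Chebotarev's theorem gives~$\ker^1(\Q,Z)\subseteq H^1(\Gamma,Z)$. The order of~$\pi_0(Z)$ is that of the fundamental group of~$H^{der}$, which is bounded. It remains to bound two groups attached to the torus~$Z^0$. The group~$H^1(\Gamma,Z^0)$ is killed by~$e$, so it is a quotient of~$H^1(\Gamma,Z^0[e])$. The group~$\pi_0((Z^0)^\Gamma)$ has at most~$n$ generators, and it is killed by~$e$ because the image of the norm map is connected.
\end{proof}

\subsection{The mass formula}
Let~$\Xi$ be the representation of~$\Gamma$ on~$X^*(H_{\ol\Q})\otimes\Q$. It has no non-zero invariants. Let~$\omega$ be the invariant form with value~$1$ on a basis of~$\h\cap M_n(\Z)$. This is also a basis of every~$\h_{\Z_p}$. The Tamagawa measure is
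\[
L(1,\Xi)^{-1}\,|\omega|_\infty\prod_pL_p(H)\,|\omega|_p,
\]
and the measure on~$H(\R)$ in Definition~\ref{def:mass} is~$\Delta^{1/2}|\omega|_\infty$. Therefore
\begin{equation}\label{eq:mass}
\mass(H)=\Delta^{1/2}\cdot\tau(H)\cdot L(1,\Xi)\cdot\prod_p\bigl(L_p(H)\,v_p(H)\bigr)^{-1}.
\end{equation}
By Proposition~\ref{prop:local}(3), the primes not dividing~$D!\,\Delta$ contribute a factor~$\asymp1$. By~\eqref{eq:localvol}, so does each of the other primes. With Lemma~\ref{lem:tam} we obtain
\begin{equation}\label{eq:logmass}
\log\bigl(\mass(H)/\Delta^{1/2}\bigr)=\log L(1,\Xi)+O_{n,D}\bigl(1+\nu(\Delta)\bigr).
\end{equation}

\begin{proof}[Proof of~\eqref{eq:BSss}]
Here~$\Xi=0$, and by Lemma~\ref{lem:degree} we may take~$D$ to depend only on~$n$. We conclude by~\eqref{eq:logmass}.
\end{proof}

\begin{proof}[Proof of~\eqref{eq:BS}]
By Proposition~\ref{prop:local}(3), the field~$F$ is unramified outside~$D!\,R$. Its degree is bounded, so every subfield~$E$ satisfies~$\log|\mathrm{disc}\,E|\ll_{n,D}1+\log R$.

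There are finitely many possible pairs~$(\Gamma,\Xi)$, and~$\Xi$ is a rational representation. By Artin's induction theorem,~$L(s,\Xi)^e=\prod_E\zeta_E(s)^{k_E}$ with bounded integers~$k_E$. Taking leading terms at~$s=1$ and applying the Brauer--Siegel theorem to the fields~$E$, we get
\[
|\log L(1,\Xi)|\leq\varepsilon\log R+O_{n,D,\varepsilon}(1).
\]
We also have~$\nu(\Delta)\leq\varepsilon\log R+O_\varepsilon(1)$. As~$\varepsilon$ is arbitrary,~\eqref{eq:logmass} implies~\eqref{eq:BS}.
\end{proof}

\section{Volumes of special subvarieties}\label{sec:special}

\begin{proof}[Proof of Corollary~\ref{cor:special}]
The group~$H_\C$ is generated by the~$\mathrm{Aut}(\C)$-conjugates of a Hodge cocharacter, and these have weights~$0,\pm1$ on~$\g$. By Lemma~\ref{lem:degree}, the degree of~$H$ is bounded. Let~$x\in X_H$ and let~$L$ be its stabiliser in~$H(\R)$. Since~$G$ is adjoint,~$L$ is compact. It contains the centre of~$H(\R)$, so~$H$ has no non-trivial character over~$\Q$. Theorem~\ref{thm:BS} applies.

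Let~$\theta$ be the Cartan involution given by~$x$. We give~$\g_\R=\R^n$ the Euclidean structure~$-\tr(\ad u\,\ad\theta v)$. It agrees with the restriction to~$\g_\R$ of the associated Hilbert--Schmidt structure on~$M_n(\R)$. As~$\h_\R$ is stable under~$\theta$, the measure of Definition~\ref{def:mass} is the corresponding Riemannian measure. Let~$K_H=K\cap H(\A_f)$. Since~$K$ is neat,~$H(\Q)$ acts freely on~$X_H\times H(\A_f)/K_H$. Thus
\[
\vol\bigl(Sh_{K_H}(H,X_H)\bigr)=[H(\wh\Z):K_H]\cdot\mass(H)/\vol(L).
\]
The index is at most~$[G(\wh\Z):K]$.

The group~$L$ is a closed subgroup of~$O(n)$, and the exponential is bi-Lipschitz on a fixed ball of~$\mathfrak{so}(n)$. Hence~$\vol(L)\gg1$. On the other hand~$L$ is the set of real points of a linear section of~$H$, which has bounded degree. Crofton's formula gives~$\vol(L)\ll1$.

Finally, by~\cite[Lem.~2.2]{UY1}, the map from~$Sh_{K_H}(H,X_H)$ onto its image is generically finite, of degree bounded independently of~$(H,X_H)$.
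\end{proof}

\section{Parametrisation of packets}\label{sec:param}
\emph{We attach to a packet an adelic orbit on the conjugacy class of~$H_0$. Its discriminant is a height function on this affine variety. The exponent~$\delta$ compares the poles of this height with those of the invariant volume form.}

\medskip
From now on we are in the setting of Theorem~\ref{thm:count}, and constants may depend on all the fixed data. We choose an embedding~$G\leq GL(n)$ and normalise Haar measures by the trace form.

Let~$K'\leq K$ be an open subgroup of index~$i$. The inverse image at level~$K'$ of a packet of volume~$v$ is a union of at most~$i$ packets, with volumes in~$[v,iv]$. The same holds for closed orbits. We may therefore assume that~$K=\prod_pK_p$ with~$K_p=G(\Z_p)$.

\subsection{The discriminant as a height}
Let~$W:=G/N$. For a field~$k\supseteq\Q$, the set~$W(k)$ is the set of~$k$-subgroups of~$G$ which are conjugate to~$H_0$ over~$\ol k$. For~$H\in W(k)$ and any basis~$e_1,\ldots,e_d$ of~$\h$, let
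\[
\eta(H):=\frac{(e_1\wedge\cdots\wedge e_d)^{\otimes2}}{\det(\tr(e_ie_j))}\in\Bigl({\bigwedge}^dM_n(k)\Bigr)^{\otimes2}.
\]
This tensor is used to define discriminants in~\cite{ELMV1} and~\cite[\S17]{EMV}. The analogue for tori of the next lemma, with a different normalisation, is in~\cite[\S5]{RY}.

\begin{lemma}\label{lem:eta}
The morphism~$\eta$ is a closed embedding of~$W$. For~$w\in W(\Q_p)$, the sup norm of~$\eta(w)$ is~$\Delta_p(w)$.
\end{lemma}

\begin{proof}
The map~$\eta$ is equivariant and~$\eta(H_0)$ determines~$\h_0$, so the stabiliser of~$\eta(H_0)$ is~$N$. If the orbit were not closed, this stabiliser would lie in a proper parabolic subgroup of~$G_\C$, by~\cite[Cor.~3.5]{Kem}. The reductive group~$H_0$ would lie in a Levi factor, and its centraliser would be infinite.

If~$e_1,\ldots,e_d$ is a basis of~$\h_{\Z_p}$, the numerator of~$\eta$ is a primitive vector. This gives the second assertion.
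\end{proof}

For a packet~$Y=Y(H,g)$, let~$O_p(Y)\subseteq W(\Q_p)$ be the~$K_p$-orbit of~$g_p^{-1}Hg_p$, and let
\[
\Delta(Y):=\prod_p\Delta_p(O_p(Y)).
\]

\begin{lemma}\label{lem:packet}
Two packets are equal or disjoint, and the orbits~$O_p(Y)$ depend only on~$Y$. There is a constant~$c$ such that, for every packet,
\begin{equation}\label{eq:volY}
c^{-1-\nu(\Delta(Y))}\leq\vol(Y)/\Delta(Y)^{1/2}\leq c^{1+\nu(\Delta(Y))}.
\end{equation}
\end{lemma}

\begin{proof}
If~$Y(H,g)$ meets~$Y(H',g')$, then~$h'g'=\gamma hgk$ with~$h\in H(\A)$, $h'\in H'(\A)$, $\gamma\in G(\Q)$ and~$k\in K$. The real component gives~$H'=\gamma H\gamma^{-1}$, and the first two assertions follow.

When~$(H',g')=(H,g)$, the real component gives~$\gamma\in H(\Q)$. Hence
\begin{equation}\label{eq:Yquot}
Y\simeq H(\Q)\backslash H(\A)/K_H,\qquad K_H:=H(\A_f)\cap g_fKg_f^{-1}.
\end{equation}
Write~$g_f\in\gamma_0\,GL(n,\wh\Z)$ with~$\gamma_0\in GL(n,\Q)$. The group~$\gamma_0^{-1}H\gamma_0$ has mass~$\vol(Y)$ and discriminant~$\Delta(Y)$. We apply~\eqref{eq:BSss}.
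\end{proof}

\subsection{The exponent}
The trace form identifies the tangent space of~$W$ at~$H$ with~$\h^\perp\subseteq\g$, and is non-degenerate on it. Its determinant is an invariant nowhere vanishing section~$\Omega$ of the square of the canonical bundle of~$W$.

Let~$\ol W$ be a smooth projective compactification of~$W$ over~$\Q$ on which the map~$(1:\eta)$ to projective space extends to a morphism. Let~$B$ be the pull-back of the hyperplane at infinity. By Lemma~\ref{lem:eta}, its support is~$\ol W\smallsetminus W$. In terms of the geometric components~$E_i$ of this boundary, we write
\[
B=\sum_ib_iE_i,\qquad\dv\Omega=-\sum_ia_iE_i,\qquad b_i\geq1.
\]

\begin{definition}\label{def:delta}
We set~$\delta:=\max_i(a_i/b_i)-1$.
\end{definition}

Thus~$\delta+1$ is the least~$s$ for which~$\dv\Omega+sB$ is effective. This condition is preserved by push-forward along a morphism between two such compactifications. It is also preserved in the other direction, because the ramification divisor is effective. So~$\delta$ does not depend on~$\ol W$, and can be computed over~$\C$.

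\begin{proof}[Proof of Corollary~\ref{cor:sym} assuming Theorem~\ref{thm:count}]
Let~$\sigma$ be the involution. The map~$g\mapsto g^{-1}\sigma(g)$ embeds~$A$ in the centre of~$G$, so~$A$ is commutative.

We work over~$\C$, with the wonderful compactification of~\cite{DP}. Let~$T$ be a maximal torus among those on which~$\sigma$ is the inversion, and let~$U^-$ be the unipotent group attached to the negative restricted roots. Then~$\ol W$ is covered by the translates of an open cell~$U^-\times\A^l$, in which the~$T$-orbit of~$H_0$ has coordinates~$z_i=t^{-2\alpha_i}$. The boundary components are the divisors~$z_i=0$.

The space~$\h_0$ is the sum of its subspace of~$T$-invariants and of the lines spanned by the~$x_\alpha+\sigma x_\alpha$. Here~$x_\alpha$ ranges over bases of the positive restricted root spaces. We have
\[
t\cdot(x_\alpha+\sigma x_\alpha)=t^\alpha(x_\alpha+t^{-2\alpha}\sigma x_\alpha).
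\]
So on the cell,~$\eta$ is~$t^{4\rho}=\prod z_i^{-n_i}$ times a regular map with no zero. Thus~$(1:\eta)$ extends to~$\ol W$, and~$b_i=n_i$. Invariance under~$U^-T$ shows that~$\Omega$ is a constant multiple of~$t^{4\rho}(du\wedge\bigwedge_idz_i/z_i)^{\otimes2}$. Hence~$a_i=n_i+2$.
\end{proof}

\subsection{Twists and integral models}\label{sec:twists}
The map~$\wt W:=G/H_0\to W$ is an~$A$-torsor. For~$w\in W(k)$, let~$\alpha(w)\in H^1(k,A)$ be the class of its fibre. It depends only on the~$G(k)$-orbit of~$w$. For~$\alpha\in H^1(\Q,A)$, the twist~$\wt W_\alpha\to W$ is a homogeneous space of~$G$, and the stabiliser of a point above~$H$ is~$H$. A point~$w\in W(k)$ lifts to~$\wt W_\alpha(k)$ if and only if~$\alpha(w)$ is the restriction of~$\alpha$.

We fix a non-empty finite set of primes~$S$, containing those which divide the order of~$A$ or of~$\Phi$ and those which are at most~$\deg H_0$. We take~$S$ large enough for all the above to spread out over~$\Z[1/S]$. This means that~$G$ and~$H_0$ are semisimple group schemes, that~$\wt W\to W$ is a finite \'etale torsor and that~$\ol W$ is smooth and projective. It also means that~$(1:\eta)$ is a morphism, that~$B$ and~$\dv\Omega$ have no vertical component, and that~$W=\ol W\smallsetminus B$. We record two consequences for~$p\notin S$.
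\begin{enumerate}
\item[(a)] If~$\Delta_p(w)=1$ then~$w\in W(\Z_p)$, and conversely. In this case~$\alpha(w)$ is unramified.
\item[(b)] If~$\alpha$ is unramified at~$p$, then~$\wt W_\alpha$ has a smooth homogeneous model over~$\Z_p$ which is finite over~$W$. So~$\wt W_\alpha(\Z_p)$ is the inverse image of~$W(\Z_p)$. By Lang's theorem and Hensel's lemma, it is non-empty and is a single~$K_p$-orbit.
\end{enumerate}

\section{Counting \texorpdfstring{$p$}{p}-adic orbits}\label{sec:orbits}
\emph{By~\S\ref{sec:local}, the measure of a~$K_p$-orbit on~$W(\Q_p)$ is determined by its discriminant, up to a bounded factor. Counting orbits then amounts to estimating a height integral, of the kind studied in~\cite{CLT}.}

\medskip
Let~$\lambda_p$ be the measure~$|\Omega|_p^{1/2}$ on~$W(\Q_p)$. All constants in this section are independent of~$p$.

\begin{lemma}\label{lem:orbitvol}
Every~$K_p$-orbit~$O\subseteq W(\Q_p)$ satisfies~$\lambda_p(O)\asymp\Delta_p(O)^{1/2}$.
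\end{lemma}

\begin{proof}
Let~$H\in O$ and let~$L$ be its stabiliser in~$K_p$. Since the decomposition~$\g=\h\oplus\h^\perp$ is orthogonal,
\[
\mu_G(K_p)=\lambda_p(O)\cdot[L:H(\Z_p)]\cdot\mu_H(H(\Z_p)).
\]
The index is at most the order~$|A|$ of~$A$. We apply~\eqref{eq:localvol} to~$G$ and to~$H$.
\end{proof}

\begin{proposition}\label{prop:localupper}
For every~$p$ and every~$\varepsilon\geq0$,
\[
\sum_{O\,:\,\Delta_p(O)>1}\Delta_p(O)^{-(\delta+\varepsilon)/2}\ll p^{-1-\varepsilon/2}.
\]
There are finitely many orbits with~$\Delta_p(O)=1$.
\end{proposition}

\begin{proof}
As~$\Delta_p(O)\geq p$ in the sum, we may assume~$\varepsilon=0$. Let~$p\notin S$, and let~$\tau_p$ be the canonical measure on~$\ol W(\Z_p)$. It gives each residue disc the mass~$p^{-\dim W}$. Near a point of~$\ol W(\F_p)$, choose an equation~$\beta$ of~$B$, and write~$\Omega=\phi\cdot(dz)^{\otimes2}$ where~$dz$ generates the canonical bundle. On the residue disc we have~$\Delta_p=|\beta|_p^{-1}$ and~$\lambda_p=|\phi|_p^{1/2}\tau_p$. Since~$\dv\Omega+(\delta+1)B$ is effective,
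\begin{equation}\label{eq:density}
\Delta_p^{-(\delta+1)/2}\,\lambda_p\leq\tau_p.
\end{equation}
By Lemma~\ref{lem:orbitvol} and~\eqref{eq:density}, the sum is~$\ll\tau_p(\{\Delta_p>1\})$. This is~$\ll1/p$, because~$B$ has~$O(p^{\dim W-1})$ points over~$\F_p$.

For each of the finitely many~$p\in S$, choose a smooth positive measure~$\tau_p$ on the compact manifold~$\ol W(\Q_p)$. Then~\eqref{eq:density} holds up to a constant, so the sum is finite. Finally, for every~$p$, the set~$\{\Delta_p=1\}$ is compact and the orbits are open.
\end{proof}

Fix a component~$E=E_i$ which attains the maximum in Definition~\ref{def:delta}, and let~$b=b_i$. Let~$F$ be a totally imaginary Galois number field over which~$E$ is defined and~$A$ is constant. We assume that~$F$ contains the~$e$-th roots of unity, where~$e$ is now the exponent of~$A$.

\begin{proposition}\label{prop:locallower}
Let~$p$ be large and completely split in~$F$. There is~$\alpha_p\in H^1(\Q_p,A)$ such that the number of orbits~$O$ with~$\Delta_p(O)=p^b$ and~$\alpha(O)=\alpha_p$ is non-zero and~$\gg p^{\delta b/2-1}$.
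\end{proposition}

\begin{proof}
We embed~$F$ in~$\Q_p$. By the Lang--Weil estimate, there are~$\gg p^{\dim W-1}$ smooth points in~$E(\F_p)$ which lie on no other component. In their residue discs, consider the points at which a local equation of~$E$ has valuation one. They form a set of~$\tau_p$-measure~$\gg1/p$, on which~$\Delta_p=p^b$ and~\eqref{eq:density} is an equality. Its~$\lambda_p$-measure is thus~$\gg p^{(\delta+1)b/2-1}$. By Lemma~\ref{lem:orbitvol} it meets~$\gg p^{\delta b/2-1}$ orbits. We conclude because~$\#H^1(\Q_p,A)\leq|A|^2$.
\end{proof}

\section{The upper bound}\label{sec:upper}
\emph{Few packets share the same local orbits. We see this by lifting to the twists~$\wt W_\alpha$, whose stabilisers are connected, and comparing rational and adelic orbits as in~\cite{BR}.}

\begin{proposition}\label{prop:upper}
For every~$c\geq1$ there is~$c'$ such that, for~$0<\varepsilon\leq1$,
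\[
\sum_Yc^{\nu(\Delta(Y))}\,\Delta(Y)^{-(\delta+\varepsilon)/2}\leq c'\varepsilon^{-c'}.
\]
\end{proposition}

Let~$\Sigma(Y)$ be the union of~$S$ and of the set of primes dividing~$\Delta(Y)$.

\begin{lemma}\label{lem:fibres}
There is~$C$ such that at most~$C^{\#\Sigma}$ packets have a given set~$\Sigma=\Sigma(Y)$ and given orbits~$O_p=O_p(Y)$ for~$p\in\Sigma$.
\end{lemma}

\begin{proof}
Let~$Y=Y(H,g)$ be such a packet. By~\S\ref{sec:twists}(a), the class~$\alpha=\alpha(H)$ is unramified outside~$\Sigma$. As~$A$ is commutative, such classes form a group. Those which are unramified outside~$S$ form a fixed finite subgroup, of index at most
\[
\prod_{p\in\Sigma\smallsetminus S}\#H^1(\Q_p,A)\leq|A|^{2\#\Sigma}.
\]
We may therefore fix~$\alpha$.

Choose~$x\in\wt W_\alpha(\Q)$ above~$H$, and let~$y=g^{-1}x\in\wt W_\alpha(\A)$. The point~$y_\infty$ lies above~$H_0$, which leaves at most~$|A|$ possibilities. For~$p\in\Sigma$, the point~$y_p$ lies in one of at most~$|A|$ orbits of~$K_p$ above~$O_p$. For~$p\notin\Sigma$, it lies in the single orbit~$\wt W_\alpha(\Z_p)$. So there are at most~$|A|^{1+\#\Sigma}$ possibilities for~$Ky$, and we may fix~$Ky$ as well.

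The point~$x$ lies in~$G(\A)y$. The~$G(\Q)$-orbits of rational points in this set inject into~$\ker^1(\Q,H)$, so their number is bounded by Lemma~\ref{lem:tam}. Finally~$G(\Q)x$ and~$Ky$ determine~$Y$, which is the image of
\[
\{g'\in G(\A)\mid g'^{-1}x\in Ky\}=H(\A)gK.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
By Lemma~\ref{lem:fibres} the sum is at most
\[
\prod_{p\in S}\Bigl(cC\sum_O\Delta_p(O)^{-\frac{\delta+\varepsilon}2}\Bigr)\cdot\prod_{p\notin S}\Bigl(1+cC\sum_{\Delta_p(O)>1}\Delta_p(O)^{-\frac{\delta+\varepsilon}2}\Bigr).
\]
By Proposition~\ref{prop:localupper}, the first product is bounded and the second one is at most a fixed power of~$\zeta(1+\varepsilon/2)$.
\end{proof}

\section{The lower bound}\label{sec:lower}
\emph{We globalise the orbits of Proposition~\ref{prop:locallower}. There are two obstructions, one from~$A$ and one from the fundamental group of~$H_0$. Both can be moved to a fixed finite set of primes, where they change the discriminant by a bounded factor.}

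\begin{proposition}\label{prop:lower}
There is a set of primes~$\mathcal P$, of positive natural density and completely split in~$F$, with the following property. For every~$p\in\mathcal P$ and every~$K_p$-orbit~$O\subseteq W(\Q_p)$, there is a packet~$Y$ such that
\[
O_p(Y)=O,\qquad\Delta(Y)\ll\Delta_p(O),\qquad\vol(Y)\ll\Delta_p(O)^{1/2}.
\]
\end{proposition}

\begin{lemma}\label{lem:kummer}
After enlarging~$S$, there is a set~$\mathcal P$ of primes outside~$S$, of positive natural density and completely split in~$F$, with the following property. For~$p\in\mathcal P$, every element of~$H^1(\Q_p,A)$ is the restriction of an element of~$H^1(\Q,A)$ which is unramified outside~$S\cup\{p\}$ and trivial over~$\R$.
\end{lemma}

\begin{proof}
Choose a prime which splits completely in~$F$, and choose~$\theta\in F^\times$ with valuation one at one place above it and zero at the others. The conjugates of~$\theta$ are a basis of a free~$\Z/e$-submodule of~$F^\times/F^{\times e}$. We enlarge~$S$ so that~$F$ is unramified outside~$S$, and so that~$O_F[1/S]$ is a principal ring in which~$\theta$ is a unit.

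Let~$\mathcal P$ be the set of split primes~$p\notin S$ below a place at which~$\theta$ generates~$\F_p^\times/\F_p^{\times e}$ while its other conjugates are~$e$-th powers. By Kummer theory and Chebotarev's theorem,~$\mathcal P$ has positive density. For~$p\in\mathcal P$, the map
\[
O_F[1/pS]^\times\to\prod_{\mathfrak p\mid p}F_{\mathfrak p}^\times/F_{\mathfrak p}^{\times e}
\]
is surjective: the conjugates of~$\theta$ give the units, and generators of the ideals~$\mathfrak p\,O_F[1/S]$ give the valuations.

Over~$F$, the group~$A$ is a product of groups~$\mu_{e'}$ with~$e'\mid e$. So every element of~$\prod_{\mathfrak p\mid p}H^1(F_{\mathfrak p},A)$ comes from a class over~$F$ which is unramified outside~$S\cup\{p\}$. We apply this to the element which is the given class at one~$\mathfrak p$ and is trivial at the others, and we take the corestriction to~$\Q$. It is trivial over~$\R$ because~$F$ is totally imaginary.
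\end{proof}

\begin{lemma}\label{lem:hasse}
Let~$Z$ be a homogeneous space of~$G$ over~$\Q$ with connected semisimple geometric stabilisers, such that~$Z(\R)\neq\emptyset$. Then~$Z(\Q)\neq\emptyset$. Moreover, for every prime~$q$ and every~$z\in Z(\A)$, there is~$x\in Z(\Q)$ which lies in~$G(\Q_v)z_v$ for all places~$v\neq q$.
\end{lemma}

\begin{proof}
As~$G$ is simply connected, the first assertion is a theorem of Borovoi~\cite[\S7]{Bor}. Let~$H$ be the stabiliser of a rational point. For a field~$k\supseteq\Q$, the~$G(k)$-orbits on~$Z(k)$ correspond to the kernel of~$H^1(k,H)\to H^1(k,G)$. The point~$z$ gives classes~$\xi_v\in H^1(\Q_v,H)$, and almost all of them are trivial by Lang's theorem.

Let~$M$ be the centre of the dual group of~$H$. It is a finite Galois module. Let~$M_v$ and~$M_\Q$ be its subgroups of local and of global invariants, and denote Pontryagin duals by~$\vee$. By~\cite[Th.~1.2, Prop.~2.6]{Ko2} there are natural maps~$H^1(\Q_v,H)\to M_v^\vee$, bijective for finite~$v$, such that the image of~$H^1(\Q,H)$ in~$\bigoplus_vH^1(\Q_v,H)$ is the kernel of the sum map to~$M_\Q^\vee$.

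The map~$M_q^\vee\to M_\Q^\vee$ is surjective. So, after changing~$\xi_q$, the family~$(\xi_v)$ comes from a class~$\xi\in H^1(\Q,H)$. The image of~$\xi$ in~$H^1(\Q,G)$ is trivial over~$\R$, hence trivial by the Hasse principle. We take~$x$ in the~$G(\Q)$-orbit which corresponds to~$\xi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Let~$S$ and~$\mathcal P$ be as in Lemma~\ref{lem:kummer}. For~$\ell\in S$, the group~$G(\Q_\ell)$ has finitely many orbits on~$W(\Q_\ell)$ (\cite[\S6.4]{PR}). We fix a set~$W_\ell$ of representatives.

Let~$p\in\mathcal P$ and~$O$ be given, and let~$\alpha$ be a global class extending~$\alpha(O)$ as in Lemma~\ref{lem:kummer}. Since~$\alpha$ is trivial over~$\R$, there is~$z_\infty\in\wt W_\alpha(\R)$ above~$H_0$. By Lemma~\ref{lem:hasse}, the variety~$\wt W_\alpha$ has points over every~$\Q_\ell$. We choose~$z_p$ above a point of~$O$. We choose~$z_\ell\in\wt W_\alpha(\Z_\ell)$ for~$\ell\notin S\cup\{p\}$, using~\S\ref{sec:twists}(b), and any~$z_\ell$ for~$\ell\in S$.

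Let~$x$ be given by Lemma~\ref{lem:hasse} for some~$q\in S$, and let~$H\in W(\Q)$ be its image. For each place~$v\notin S$, choose~$g_v\in G(\Q_v)$ with~$g_v^{-1}x=z_v$. By~\S\ref{sec:twists}(b) we may take~$g_\ell\in K_\ell$ for almost all~$\ell$. For~$\ell\in S$, choose~$g_\ell$ with~$g_\ell^{-1}Hg_\ell\in W_\ell$.

Then~$Y=Y(H,g)$ is a packet with~$O_p(Y)=O$. Its local discriminant is~$1$ outside~$S\cup\{p\}$ and is bounded at the primes of~$S$. In particular~$\nu(\Delta(Y))\leq1+\#S$, and~\eqref{eq:volY} gives the bound on the volume.
\end{proof}

\section{Proof of Theorem~\ref{thm:count}}\label{sec:proof}

\subsection{Packets}
Let~$P$ be large. We apply Proposition~\ref{prop:lower} to the primes~$p\in\mathcal P\cap[P/2,P]$ and to the orbits given by Proposition~\ref{prop:locallower}. The resulting packets are distinct: the discriminant determines~$p$ as its only large prime factor, and then~$O=O_p(Y)$. Hence, for some constant~$C$,
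\begin{equation}\label{eq:lower}
\mathcal N(CP^{b/2})\gg\frac P{\log P}\cdot\max\{1,P^{\delta b/2-1}\}.
\end{equation}
This gives the lower bound in~\eqref{eq:count}.

By~\eqref{eq:volY} and Proposition~\ref{prop:upper}, there is~$c$ such that
\begin{equation}\label{eq:series}
\sum_Y\vol(Y)^{-\delta-\varepsilon}\ll\varepsilon^{-c}\qquad\text{for }0<\varepsilon\leq1.
\end{equation}
By~\eqref{eq:volY} the volumes are bounded away from zero. So~\eqref{eq:lower} shows that~$\sum_Y\vol(Y)^{-t}$ diverges for~$t<2/b$, and thus~$\delta\geq2/b>0$. Therefore~$\mathcal N(V)\leq V^{\delta+\varepsilon}\sum_Y\vol(Y)^{-\delta-\varepsilon}$. Taking~$\varepsilon=1/\log V$ gives the upper bound in~\eqref{eq:count}.

\subsection{Closed orbits}
We now make the additional assumptions of the theorem. By the Borel density theorem, every closed~$H_0(\R)$-orbit of finite volume lies in a packet.

\begin{lemma}\label{lem:classnumber}
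The orbits in a packet~$Y$ all have the same volume. Their number~$h(Y)$ is at most~$C^{1+\nu(\Delta(Y))}$, for a constant~$C$.
\end{lemma}

\begin{proof}
We use~\eqref{eq:Yquot}. Let~$\pi:\wt H\to H$ be the simply connected cover. As~$N$ acts trivially on~$\Phi$, the kernel of~$\pi$ is isomorphic to~$\Phi$ as a Galois module. The subgroup~$\pi(\wt H(\A))$ contains the commutators of~$H(\A)$. By strong approximation, the double cosets~$H(\Q)\,u\,H(\R)K_H$, for~$u\in H(\A)$, are the cosets of the normal subgroup
\[
J:=H(\Q)\cdot\pi(\wt H(\A))\cdot H(\R)\cdot K_H.
\]
So the orbits have the same volume, and~$h(Y)=[H(\A):J]$.

Let~$\Pi$ be the restricted product of the groups~$H^1(\Q_p,\Phi)$ with respect to their unramified subgroups~$\Pi_p$. The coboundary~$\partial:H(\A_f)\to\Pi$ is surjective, with kernel~$\pi(\wt H(\A_f))$. Thus~$h(Y)$ is the index of~$\partial H(\Q)\cdot\partial K_H$ in~$\Pi$.

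By the Hasse principle,~$\partial H(\Q)$ contains the image~$\Pi_\Q$ of the global classes which are trivial over~$\R$. For~$p\notin\Sigma(Y)$, Proposition~\ref{prop:local}(3) and Lang's theorem show that~$\partial K_H$ contains~$\Pi_p$. Therefore
\[
h(Y)\leq\Bigl[\Pi:\Pi_\Q\cdot\prod_{p\notin S}\Pi_p\Bigr]\cdot\prod_{p\in\Sigma(Y)\smallsetminus S}\#\Pi_p.
\]
The first factor does not depend on~$Y$. It is finite, because the class numbers of~$H_0$ and the group~$H^1(\R,\Phi)$ are finite. Each~$\#\Pi_p$ is at most the order of~$\Phi$.
\end{proof}

The lower bound for orbits follows from the one for packets, since packets are disjoint. For the upper bound, the sum of~$\vol^{-\delta-\varepsilon}$ over the closed orbits of finite volume is
\[
\sum_Yh(Y)^{1+\delta+\varepsilon}\,\vol(Y)^{-\delta-\varepsilon}.
\]
By Lemma~\ref{lem:classnumber},~\eqref{eq:volY} and Proposition~\ref{prop:upper}, it satisfies a bound of the form~\eqref{eq:series}. We take again~$\varepsilon=1/\log V$. This completes the proof of Theorem~\ref{thm:count}.

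\end{document}
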